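\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AND}{\quad\text{and}\quad}

\title{Ramanujan graphs of all degrees with logarithmic girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that biregular bipartite Ramanujan graphs of logarithmic girth exist for every pair of degrees.
The girth matches the Erd\H{o}s--Sachs bound, which for $d$-regular graphs on $n$ vertices is $(1-o(1))\log_{d-1} n$.
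The same holds for one-sided Ramanujan covers of an arbitrary base graph.
The main tool is a quantitative form of the method of interlacing polynomials: in a graph of girth $g$, some Ramanujan signing does as well as a random signing on any given Lipschitz test, up to an error exponentially small in $g$.
The proof is inductive, and alternates lifts that move short cycles apart with lifts that destroy them.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper adds control of short cycles to the method of interlacing polynomials.
The Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS} and Margulis \cite{Margulis} are extremal in two ways.
Their nontrivial eigenvalues lie in the spectrum of the regular tree, and their girth grows logarithmically with the number of vertices.
These constructions, and their extension by Morgenstern \cite{Morgenstern}, require $d-1$ to be a prime power.

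Marcus, Spielman and Srivastava \cite{MSS1,MSS4} removed the restriction on the degree by working with expected characteristic polynomials.
Gribinski and Marcus then developed the rectangular additive convolution \cite{GM1} in order to construct biregular Ramanujan graphs of prescribed sizes \cite{GM2}.
The girth is lost in all of these arguments.
An interlacing family certifies that one of exponentially many graphs has the right spectrum, and the certificate says nothing else about that graph.

Our purpose is to recover the girth, for all degrees and with no loss in the eigenvalue bound.
To do so we show that the graph selected by an interlacing family can be made to resemble a random one in any prescribed respect, provided that the measure of resemblance is not too sensitive to individual edges.

\subsection{Previous work}\label{sec:previous}

A connected $(c,d)$-biregular bipartite graph has the trivial eigenvalues $\pm\sqrt{cd}$.
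As in \cite{MSS1,GM2}, we call it \emph{Ramanujan} if all of its other eigenvalues have absolute value at most $\sqrt{c-1}+\sqrt{d-1}$.
This number is the spectral radius of the biregular tree.
For a general graph $G$, write $\rho(G)$ for the spectral radius of the universal cover.
The \emph{new} eigenvalues of a cover of $G$ are those that are not inherited from $G$.

\begin{theorem}[Marcus, Spielman, Srivastava \cite{MSS1}]\label{thm:mss}
Every connected graph $G$ has a $2$-lift whose new eigenvalues are at most $\rho(G)$.
\end{theorem}

Iterating from $K_{c,d}$ gives infinitely many Ramanujan graphs of each pair of degrees.
Hall, Puder and Sawin \cite{HPS} extended Theorem~\ref{thm:mss} to covers with any number of sheets.
The root bound of \cite{GM1} gives the following, where multiple edges are allowed.

\begin{theorem}[Gribinski, Marcus \cite{GM2}]
For all $n,k,d$ there is a $(d,kd)$-biregular bipartite graph, with parts of sizes $kn$ and $n$, whose second eigenvalue is at most $\sqrt{d-1}+\sqrt{kd-1}$.
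\end{theorem}

None of these results bounds the girth from below.
Neither does the theorem of Huang, McKenzie and Yau \cite{HMY} that a large random regular graph is Ramanujan with probability about $0.69$.

With no condition on the spectrum, Erd\H{o}s and Sachs \cite{ES} showed that there are $d$-regular graphs of girth $(1-o(1))\log_{d-1}n$.
Gallager \cite{Gallager} gave a biregular analogue, and Hoory \cite{Hoory} extended the bound to covers of any graph.
Linial and Simkin \cite{LS} reached the same constant with a random greedy process.
Large girth has also been combined with eigenvalue bounds that exceed the Ramanujan bound \cite{AGS,Paredes}.
To our knowledge, the exact bound has been combined with logarithmic girth only by arithmetic constructions, for special degrees (see \cite{EFMP} for the biregular case).

Throughout, $G$ is a finite connected simple graph of minimum degree at least $2$ that is not a cycle.
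We write $\rho=\rho(G)$.
We write $\Lambda>1$ for the Perron eigenvalue of the nonbacktracking matrix of $G$, which is the growth rate of balls in the universal cover.
Our main theorem is the following.

\begin{theorem}\label{thm:main}
There is an infinite sequence $G=G_0,G_1,G_2,\dots$ in which each graph is a $2$-lift of the one before, all new eigenvalues are smaller than $\rho$, and
\[
\girth(G_j)\ \geq\ (1-o(1))\log_\Lambda |V(G_j)| \qquad (j\to\infty).
\]
\end{theorem}

This is the bound of Erd\H{o}s--Sachs and Hoory.
It is within a factor of $2$ of the best possible, since counting the vertices of a ball shows that a cover on $n$ vertices has girth at most $2\log_\Lambda n+O(1)$.

The new eigenvalues of a bipartite $2$-lift are symmetric about $0$.
For $G=K_{c,d}$ we have $\Lambda=\sqrt{(c-1)(d-1)}$, and so we obtain the following.

\begin{corollary}\label{cor:bireg}
Let $c,d\geq2$, not both equal to $2$.
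For every $j\geq 0$ there is a simple $(c,d)$-biregular Ramanujan graph on $n=(c+d)2^j$ vertices, and these graphs can be chosen to have girth at least
\[
(2-o(1))\,\frac{\log n}{\log\big((c-1)(d-1)\big)} .
\]
In particular, for every $d\geq3$ there are infinitely many $d$-regular bipartite Ramanujan graphs of girth at least $(1-o(1))\log_{d-1}n$.
\end{corollary}

The $2$-lifts of a cover $H$ of $G$ are described by signings $s:E(H)\to\{\pm1\}$.
We call a signing \emph{Ramanujan} if all new eigenvalues of its lift are smaller than $\rho$.
The main tool in the proof is the next theorem, which makes no reference to counting cycles and may have other uses.

\begin{theorem}\label{thm:test}
There are constants $K,\kappa>0$, depending only on $G$, with the following property.
Let $H$ be a cover of $G$ of girth at least $g$.
Let $\Phi$ be a real function on the signings of $H$ that changes by at most $b_e$ when the sign of the edge $e$ is changed.
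Then some Ramanujan signing $s$ satisfies
\[
\Phi(s)\ \leq\ \E\,\Phi+Ke^{-\kappa g}\sum_{e\in E(H)}b_e ,
\]
where the expectation is over a uniformly random signing.
\end{theorem}

The constants do not depend on the size of $H$, and nothing is assumed about the spectrum of $H$.

\subsection{Structure}

Section~\ref{sec:lifts} recalls the facts about lifts and interlacing that we need.
Section~\ref{sec:weights} assigns a weight to each cycle, which bounds the effect of its sign on the expected characteristic polynomial.
Section~\ref{sec:selections} uses these weights to prove Theorem~\ref{thm:test}, together with a simpler lemma that prescribes the signs of disjoint cycles.
Section~\ref{sec:inductions} turns the two results into induction steps, and Section~\ref{sec:tower} combines the steps to prove Theorem~\ref{thm:main}.
Section~\ref{sec:examples} gives examples and Section~\ref{sec:further} lists open problems.
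The construction of the weights for an irregular base graph is left to an Appendix.
For biregular graphs they are explicit.

\subsection{Motivation for this work}

Biregular graphs arise as Tanner graphs of codes, an application pointed out in \cite{GM2}.
There both properties are wanted: eigenvalue bounds give expansion, and the analysis of iterative decoding relies on the absence of short cycles \cite{Gallager}.

The proof follows the strategy of \cite{GM1,GM2} in studying an expected characteristic polynomial at and beyond its largest root.
It does not use the convolution itself.
We work with $2$-lifts, for which the expected polynomial has an exact expansion over cycles.
In that expansion a cycle of negative sign contributes a positive term, so making disjoint cycles negative is harmless for the root bound.
It also destroys those cycles in the lift.

The difficulty is that short cycles need not be disjoint.
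Random lifts would separate them, but we can only use Ramanujan lifts.
Theorem~\ref{thm:test} shows that Ramanujan lifts can separate them almost as quickly as random ones.

\section{The Lifts}\label{sec:lifts}

Covers of $G$ are finite, and are simple graphs because $G$ is.
Constants, including those in $O(\cdot)$, depend only on $G$.

For directed edges $e=(u,v)$ and $f=(v,w)$ with $w\neq u$ we write $e\to f$, and we write $\bar e=(v,u)$.
A \emph{walk} always means a nonbacktracking walk $e_1\to\dots\to e_k$, or the walk of length $0$ at a vertex.
The nonbacktracking matrix of $G$ is the $0$--$1$ matrix of the relation $\to$.
Our assumptions on $G$ make it irreducible.
We use two standard facts about a cover $H$.
\begin{enumerate}
\item[(W1)] The number of walks of length at most $k$ from a given vertex is $O(\Lambda^k)$.
\item[(W2)] If $H$ has girth at least $g$, then two distinct walks with the same endpoints have total length at least $g$. In particular, a walk of length less than $g$ repeats no vertex.
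\end{enumerate}

Given a signing $s$, the lift $H^s$ has vertex set $V(H)\times\{\pm1\}$.
It joins $(u,a)$ to $(v,b)$ when $uv$ is an edge with $s_{uv}=ab$.
Its new eigenvalues are the eigenvalues of the signed adjacency matrix $A_s$ \cite{BL}.
For a set $Z$ of edges, write $s(Z)=\prod_{e\in Z}s_e$.
Passing to a lift never decreases the girth.

\begin{lemma}\label{lem:cycles}
Let $H$ have girth at least $g$, and let $L<2g$.
Every cycle of length at most $L$ in $H^s$ maps isomorphically onto a cycle $C$ of $H$ with $s(C)=1$.
The preimage of such a $C$ consists of two disjoint copies of $C$.
\end{lemma}
\begin{proof}
The cycle projects to a closed walk.
If this walk passed through a vertex twice, it would split into two nontrivial closed walks, each of length at least $g$ by (W2).
So it is a cycle.
The remaining claims follow from the definition of $H^s$.
\end{proof}

\subsection{Expected polynomials}

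The matching polynomial of a graph $S$ on $n$ vertices is
\[
\mu_S(x)=\sum_k(-1)^km_k\,x^{n-2k},
\]
where $m_k$ is the number of matchings with $k$ edges.
Expanding the determinant over permutations gives
\[
\det(xI-A_s)=\sum_{\cC}(-2)^{|\cC|}\,s(\cC)\,\mu_{H-\cC}(x).
\]
Here $\cC$ runs over all families of vertex-disjoint cycles, including the empty family.
We write $s(\cC)$ for the product of the signs of their edges and $H-\cC$ for the graph obtained by deleting their vertices (see \cite{Godsil}).

Order the edges of $H$ as $e_1,\dots,e_M$ and let $F_m=\{e_1,\dots,e_m\}$.
For a signing $s$ of $F_m$, let $f_s$ be the average characteristic polynomial over all extensions of $s$.
A family that uses an edge outside $F_m$ averages to zero, so
\begin{equation}\label{eq:expand}
f_s(x)=\sum_{\cC\subseteq F_m}(-2)^{|\cC|}\,s(\cC)\,\mu_{H-\cC}(x).
\end{equation}
The case $m=0$ is the identity $f_\emptyset=\mu_H$ of Godsil and Gutman \cite{GG}.
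The two \emph{children} $s+$ and $s-$ of $s$ are its extensions to $F_{m+1}$.
They satisfy $f_{s+}+f_{s-}=2f_s$.

\begin{theorem}[Marcus, Spielman, Srivastava \cite{MSS1}]\label{thm:rr}
If the signs $s_e$ are independent, with arbitrary distributions on $\{\pm1\}$, then $\E\det(xI-A_s)$ is real rooted.
Consequently $f_{s+}$ and $f_{s-}$ have a common interlacing.
\end{theorem}

We use only the following part of the last statement.
If $\lambda_1\geq\lambda_2$ denote the two largest roots, then
\begin{equation}\label{eq:interlace}
\max\{\lambda_2(f_{s+}),\lambda_2(f_{s-})\}\leq\min\{\lambda_1(f_{s+}),\lambda_1(f_{s-})\}.
\end{equation}

\begin{definition}
A signing $s$ of $F_m$ is \emph{safe} if $f_s(x)>0$ for all $x\geq\rho$.
\end{definition}

A signing of all the edges is safe exactly when it is Ramanujan.
The next lemma shows that safety can be tracked by a single value of the polynomial.

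\begin{lemma}\label{lem:child}
If $s$ is safe and $s'$ is a child of $s$ with $f_{s'}(\rho)>0$, then $s'$ is safe.
In particular, every safe signing extends to a Ramanujan signing.
\end{lemma}
\begin{proof}
Let $y$ be the right side of \eqref{eq:interlace}.
It lies between the two largest roots of each child, so $f_{s+}(y)\leq0$ and $f_{s-}(y)\leq0$.
Hence $f_s(y)\leq0$, and so $y<\rho$.
Thus $f_{s'}$ has at most one root in $[\rho,\infty)$, counted with multiplicity.
Since $f_{s'}$ is monic and $f_{s'}(\rho)>0$, it has none.
For the last claim, at least one child has a positive value at $\rho$, because the two values average to $f_s(\rho)$.
\end{proof}

\section{The weight of a cycle}\label{sec:weights}

We now estimate the terms of \eqref{eq:expand} using the resolvent of the universal cover at the edge of its spectrum.
Such resolvent weights are standard, and we learned of their connection with nonbacktracking walks from \cite{AFH}.
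The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:weights}
There are positive numbers $\gamma_e$ and $h_e$, indexed by the directed edges of $G$, and constants $K_0\geq1$ and $0<\theta<1$, such that:
\begin{enumerate}
\item[a.] $1/\gamma_e=\rho-\sum_{f:\,e\to f}\gamma_f$ for every $e$;
\item[b.] $\rho-\sum_{w\sim v}\gamma_{(v,w)}\geq1/K_0$ for every vertex $v$;
\item[c.] the matrix $P$, with $P(e,f)=\gamma_f^2h_f/h_e$ if $e\to f$ and $P(e,f)=0$ otherwise, has row sums at most $1$;
\item[d.] $P(e_0,e_1)\cdots P(e_{k-1},e_k)\leq K_0\theta^k$ for every walk $e_0\to\dots\to e_k$.
\end{enumerate}
\end{lemma}

We pull $\gamma$ and $h$ back to the directed edges of a cover $H$, where all four properties continue to hold.
The \emph{weight} $\gamma(C)$ of an oriented cycle is the product of $\gamma_e$ over its edges.
The factors $h_e$ cancel around a cycle, so $\gamma(C)^2$ is the product of the entries of $P$ around $C$.

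The first estimate is the induction of Heilmann and Lieb \cite{HL}, carried out with these weights.

\begin{lemma}\label{lem:ratio}
Let $H$ be a cover of $G$ and let $x\geq\rho$.
Then $\mu_S(x)>0$ for every induced subgraph $S$ of $H$.
Moreover, there is a constant $K_1$ such that every family $\cC$ of vertex-disjoint cycles, oriented in any way, satisfies
\[
\frac{\mu_{H-\cC}(x)}{\mu_H(x)}\leq\prod_{C\in\cC}K_1\gamma(C).
\]
\end{lemma}
\begin{proof}
We prove by induction on $|S|$ that $\mu_S(x)>0$ and that every $v\in S$ satisfies
\begin{enumerate}
\item[(i)] $\mu_{S-v}(x)/\mu_S(x)\leq K_0$, and
\item[(ii)] $\mu_{S-v}(x)/\mu_S(x)\leq\gamma_{(u,v)}$ whenever $u$ is a neighbor of $v$ outside $S$.
\end{enumerate}
The empty graph has $\mu=1$.
For the inductive step, the recurrence for the matching polynomial and (ii) for $S-v$ give
\[
\frac{\mu_S(x)}{\mu_{S-v}(x)}
=x-\sum_{w\in S,\ w\sim v}\frac{\mu_{S-v-w}(x)}{\mu_{S-v}(x)}
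\geq\rho-\sum_{w\in S,\ w\sim v}\gamma_{(v,w)}.
\]
Property b.\ now gives positivity and (i), and Property a.\ gives (ii).

Delete the vertices of each cycle in their cyclic order.
Use (i) for the first vertex and (ii) for the others.
This proves the bound with $K_1=K_0/\min_e\gamma_e$.
\end{proof}

The second estimate is where the girth enters.

\begin{lemma}\label{lem:squares}
There are constants $K_2,\kappa>0$ such that, for every cover $H$ of girth at least $g$ and every $F\subseteq E(H)$,
\[
\sum_{C\subseteq F}\gamma(C)^2\leq K_2\,e^{-2\kappa g}\,|F| ,
\]
where the sum is over oriented cycles.
\end{lemma}
\begin{proof}
We may assume $g\geq3$.
View $P$ as a Markov chain on the directed edges of $H$ that may be killed at each step.
Fix a directed edge $e$.
Let $p_\ell$ be the sum of $\gamma(C)^2$ over the oriented cycles of length $\ell$ that contain $e$.
This is the probability that the chain started at $e$ travels once around such a cycle, in which case it first returns to $e$ at time $\ell$.
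Hence $\sum_\ell p_\ell\leq1$.

Let $k=\lfloor(g-3)/2\rfloor$.
A walk $e_0\to\dots\to e_k$ has length less than $g/2$, so by (W2) it is determined by $e_0$ and $e_k$.
By Property d., every entry of $P^k$ is therefore at most $K_0\theta^k$.
The same is true of $P^\ell$ for $\ell\geq k$, by Property c.
Since $p_\ell=0$ for $\ell<g$, we get $p_\ell\leq K_0\theta^k$ for all $\ell$.
By Cauchy--Schwarz,
\[
\sum_\ell\frac{p_\ell}{\ell}\leq\Big(\sum_\ell p_\ell^2\Big)^{1/2}\Big(\sum_\ell\frac1{\ell^2}\Big)^{1/2}\leq2\,(K_0\theta^k)^{1/2}.
\]
Now sum over the $2|F|$ directed edges of $F$.
Each oriented cycle in $F$ of length $\ell$ is counted $\ell$ times, each time with the factor $1/\ell$.
\end{proof}

\section{Selections}\label{sec:selections}

This section gives two ways to choose a Ramanujan signing.
The first prescribes the signs of certain cycles exactly.
The second is Theorem~\ref{thm:test}.

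\subsection{The case of disjoint cycles}

\begin{lemma}\label{lem:negative}
Let $\cD$ be a family of vertex-disjoint cycles in a cover $H$ of $G$.
Then some Ramanujan signing makes every cycle of $\cD$ negative.
\end{lemma}
\begin{proof}
Put the edges of $\cD$ first in the ordering, and sign them so that each cycle of $\cD$ is negative.
These edges contain no other cycles.
By \eqref{eq:expand}, the resulting partial signing $s$ has
\[
f_s(x)=\sum_{\cC\subseteq\cD}2^{|\cC|}\mu_{H-\cC}(x).
\]
Every term is positive for $x\geq\rho$, by Lemma~\ref{lem:ratio}.
So $s$ is safe, and Lemma~\ref{lem:child} applies.
\end{proof}

\subsection{The case of a Lipschitz test}

We descend the interlacing family at random, and show that the resulting signing has small relative entropy with respect to the uniform one.
The passage from entropy to a coupling is Marton's argument \cite{Marton}.
The entropy bound holds for \emph{every initial segment} of the edges, and this is what allows the numbers $b_e$ to be very unequal.

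\begin{proof}[Proof of Theorem~\ref{thm:test}]
Order the edges so that $b_1\geq b_2\geq\dots\geq b_M\geq0$, where $b_i=b_{e_i}$.
The empty signing is safe, by Lemma~\ref{lem:ratio}.
From a safe signing $s$, move to the child $s\pm$ with probability proportional to $\max\{f_{s\pm}(\rho),0\}$.
By Lemma~\ref{lem:child}, this process visits only safe signings and ends at a random Ramanujan signing $\sigma$.
Let $\nu_m$ be the distribution of the first $m$ signs of $\sigma$.

The normalizing constant at $s$ is at least $f_{s+}(\rho)+f_{s-}(\rho)=2f_s(\rho)$.
Multiplying the transition probabilities, we find that every $s$ in the support of $\nu_m$ satisfies
\[
2^m\nu_m(s)\leq\frac{f_s(\rho)}{\mu_H(\rho)}.
\]
Let $D_m=\sum_s\nu_m(s)\ln(2^m\nu_m(s))$ be the relative entropy of $\nu_m$ with respect to the uniform distribution.
By Jensen's inequality,
\[
e^{D_m}\leq\sum_s2^m\nu_m(s)^2\leq2^{-m}\sum_{s\in\{\pm1\}^m}\left(\frac{f_s(\rho)}{\mu_H(\rho)}\right)^2 .
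\]
Distinct families $\cC$ have distinct edge sets, so the functions $s\mapsto s(\cC)$ in \eqref{eq:expand} are orthonormal.
Parseval's identity and Lemma~\ref{lem:ratio} then give
\[
e^{D_m}\leq\sum_{\cC\subseteq F_m}4^{|\cC|}\left(\frac{\mu_{H-\cC}(\rho)}{\mu_H(\rho)}\right)^2\leq\prod_{C\subseteq F_m}\big(1+4K_1^2\gamma(C)^2\big).
\]
Set $K=K_1\sqrt{2K_2}$ and $\eta=Ke^{-\kappa g}$.
By Lemma~\ref{lem:squares},
\begin{equation}\label{eq:entropy}
D_m\leq2\eta^2m\qquad\text{for all }m\leq M.
\end{equation}

We now couple $\sigma$ with a uniform signing $\tau$.
Let $q_i$ be the conditional probability that $\sigma_i=1$ given $\sigma_1,\dots,\sigma_{i-1}$.
Take independent uniform variables $\xi_i\in[0,1]$.
Set $\sigma_i=1$ when $\xi_i<q_i$, and $\tau_i=1$ when $\xi_i<1/2$.
Then
\[
\beta_i:=\mathbb{P}(\sigma_i\neq\tau_i)=\E\,|q_i-1/2|.
\]
The chain rule for relative entropy and Pinsker's inequality give $2\sum_{i\leq m}\beta_i^2\leq D_m$.
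By \eqref{eq:entropy} and Cauchy--Schwarz, $\sum_{i\leq m}\beta_i\leq\eta m$ for every $m$.
Summing by parts, with $b_{M+1}=0$, we get
\[
\E\,\Phi(\sigma)-\E\,\Phi(\tau)\leq\sum_ib_i\beta_i=\sum_m(b_m-b_{m+1})\sum_{i\leq m}\beta_i\leq\eta\sum_ib_i .
\]
Some value of $\sigma$ has $\Phi(\sigma)\leq\E\,\Phi(\sigma)$, and every value of $\sigma$ is Ramanujan.
\end{proof}

\begin{remark}
The case $m=M$ shows that Ramanujan signings are abundant.
They make up a fraction at least $e^{-2\eta^2M}$ of all signings, and a uniform signing is on average within $\eta M$ sign changes of one of them.
\end{remark}

\section{Inductions}\label{sec:inductions}

A \emph{Ramanujan tower} of height $T$ over $H$ is a sequence of $T$ successive lifts by Ramanujan signings.
We prove two lemmas about such towers.
The first destroys short cycles when they are well separated, and the second separates them.

\begin{lemma}\label{lem:break}
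Let $H$ be a cover of $G$ of girth at least $g$, and let $L<2g$.
Suppose that each cycle of length at most $L$ shares a vertex with fewer than $R$ other such cycles, where $R$ is a positive integer.
Then there is a Ramanujan tower of height $R$ over $H$ whose last graph has girth greater than $L$.
\end{lemma}
\begin{proof}
Color the cycles of length at most $L$ greedily with $R$ colors, so that cycles of the same color are disjoint.
By Lemma~\ref{lem:cycles}, at every level of a tower over $H$, each cycle of length at most $L$ is a copy of one of these and inherits its color.
The cycles of a given color are still disjoint, since they are components of the preimage of a disjoint union of cycles.
At step $i$, use Lemma~\ref{lem:negative} to make all cycles of color $i$ negative.
By Lemma~\ref{lem:cycles}, that color does not occur again.
\end{proof}

For the rest of this section, $g$ is larger than a suitable constant, and we set
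\begin{equation}\label{eq:params}
\eps=\frac1{\sqrt{\ln g}},\qquad L=\lfloor(1+\eps)g\rfloor,\qquad p=\left\lfloor\tfrac14\log_2g\right\rfloor .
\end{equation}
In particular $\eps\leq1/20$, $p\geq8$ and $4^p\leq\sqrt g$.
A cycle is \emph{short} if its length is at most $L$.
Let $W_k(H)$ be the maximum, over vertices $u$ and $v$, of the number of walks of length at most $k$ from $u$ to $v$.
This quantity cannot increase in a lift.

\begin{lemma}\label{lem:thin}
Let $H$ be a cover of $G$ with $n$ vertices and girth at least $g$.
There is a Ramanujan tower over $H$ of height at most
\[
1+\frac{1+2\log_2n+(p+1)\log_2\big(L\,W_L(H)\big)}{p-4}
\]
whose last graph $H'$ has the following properties.
\begin{enumerate}
\item[a.] $W_L(H')\leq g^7$.
\item[b.] Each short cycle of $H'$ shares a vertex with fewer than $2\cdot4^p$ other short cycles.
\end{enumerate}
\end{lemma}

Property b.\ is what Lemma~\ref{lem:break} requires.
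Property a.\ is passed on to the next round of the induction, and is responsible for the constant $1$ in Theorem~\ref{thm:main}.

\subsection{The potential}

We treat the two properties together by giving $H$ two kinds of \emph{sites}.
Each site has a set of \emph{items}, and each item $i$ has a set $Z(i)$ of at most $L$ edges.
\begin{enumerate}
\item A \emph{pair site} is an ordered pair $(u,v)$ of vertices.
Its items are the walks of length at most $L$ from $u$ to $v$.
The set $Z(i)$ consists of the edges that the walk uses an odd number of times.
\item A \emph{cycle site} is a short cycle $C$.
Its items are the pairs $(C',J)$, where $C'\neq C$ is a short cycle and $J$ is a connected component of the graph $C\cap C'$.
The set $Z(i)$ is the edge set of $C'$.
\end{enumerate}
Let $X(\omega)$ be the number of items of the site $\omega$.
Set $m(\omega)=g^6$ for pair sites and $m(\omega)=2$ for cycle sites.

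\begin{lemma}\label{lem:mult}
If $H$ has girth at least $g$, then at most $m(\omega)$ items of a site $\omega$ have the same set $Z(i)$.
\end{lemma}
\begin{proof}
Consider a walk of length at most $L$ from $u$ to $v$, with a given set $Z$.
Its first $g-1$ steps use distinct edges, so at most $L-g+1$ steps use an edge that was used earlier.
Hence at most $2(L-g+1)\leq g/10+2$ steps lie on edges that are used more than once.

Cut the walk into blocks of $\lfloor g/5\rfloor$ steps, followed by a shorter remainder.
For large $g$ there are at most five blocks, and each contains a step whose edge is used exactly once.
That edge belongs to $Z$.
Mark the starting vertex of one such step in each block.
The marks cut the walk into pieces of length less than $g/2$.
By (W2), the walk is determined by $u$, $v$ and the list of marked vertices.
The edges of $Z$ have at most $2L$ endpoints, so there are at most $(2L+1)^5\leq g^6$ such lists.

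Now consider two distinct short cycles $C$ and $C'$ whose intersection has $k\geq 1$ components.
The rest of $C'$ consists of $k$ arcs, each with both ends on $C$ and no edge in $C$.
The ends of an arc are also joined within $C$ by a walk of length at most $L/2$.
By (W2), each arc has length at least $g-L/2>L/3$.
Therefore $k\leq2$.
\end{proof}

For a signing $s$ and a sign $t\in\{\pm1\}$, let $X_s^t(\omega)$ be the number of items $i$ of $\omega$ with $s(Z(i))=t$.

\begin{lemma}\label{lem:sites}
Let $H$ have girth at least $g$.
Each site $\omega'$ of $H^s$ lies over a site $\omega$ of $H$ of the same kind.
It can be given a sign $t$ so that $X(\omega')\leq X_s^t(\omega)$, in such a way that at most two sites over $\omega$ receive each sign.
\end{lemma}
\begin{proof}
Give the pair site $((u,a),(v,b))$ the sign $t=ab$.
Its items correspond exactly to the walks from $u$ to $v$ of length at most $L$ and sign $ab$.

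Give every cycle site the sign $t=1$.
By Lemma~\ref{lem:cycles}, a short cycle $\tilde C$ of $H^s$ is one of two disjoint copies of a short cycle $C$.
Let $(\tilde C',\tilde J)$ be an item of $\tilde C$.
Then $\tilde C'$ is a copy of a short cycle $C'$ with $s(C')=1$, and $C'\neq C$ because $\tilde C'$ meets $\tilde C$.
The image of $\tilde J$ lies in a component $J$ of $C\cap C'$.
This component is a path.
Its lift through a vertex of $\tilde J$ lies in both $\tilde C$ and $\tilde C'$, and so equals $\tilde J$.
The item $(C',J)$ determines $(\tilde C',\tilde J)$, since $\tilde J$ is the lift of $J$ in $\tilde C$ and $\tilde C'$ is the copy of $C'$ that contains it.
\end{proof}

Call a site \emph{crowded} if $X(\omega)\geq4^pm(\omega)$, and define
\[
\Psi(H)=\sum_{\omega\text{ crowded}}X(\omega)^p .
\]

\begin{lemma}\label{lem:potential}
Every cover $H$ of girth at least $g$ has a Ramanujan signing $s$ with
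\[
\Psi(H^s)\leq2^{4-p}\,\Psi(H).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sites}, a crowded site of $H^s$ lies over a crowded site of $H$, and
\[
\Psi(H^s)\leq\Phi(s):=2\sum_{\omega\text{ crowded}}\ \sum_{t=\pm1}X_s^t(\omega)^p .
\]

Fix a crowded site $\omega$ and a sign $t$, and write $X=X(\omega)$ and $m=m(\omega)$.
The quantity $X_s^t(\omega)^p$ counts the ordered $p$-tuples of items that all have sign $t$.
Regard the sets $Z(i)$ as vectors over $\mathbb{F}_2$.
A tuple whose vectors are linearly independent is counted with probability $2^{-p}$ under a uniform signing.
In any other tuple there is a position $j$ whose vector lies in the span of the $j-1$ vectors before it.
By Lemma~\ref{lem:mult}, the number of such tuples is at most
\[
\sum_{j=1}^pm\,2^{j-1}X^{p-1}\leq m\,2^pX^{p-1}\leq2^{-p}X^p .
\]
Hence $\E\,X_s^t(\omega)^p\leq2^{1-p}X^p$, and so $\E\,\Phi\leq2^{3-p}\Psi(H)$.

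The function $\Phi$ is a sum of $4\Psi(H)$ indicator functions, each depending on at most $pL$ signs.
So Theorem~\ref{thm:test} applies with $\sum_eb_e\leq4pL\,\Psi(H)$.
It gives a Ramanujan signing with
\[
\Phi(s)\leq\big(2^{3-p}+4pLKe^{-\kappa g}\big)\Psi(H).
\]
Since $2^{-p}\geq g^{-1/4}$, the second term in the parentheses is smaller than the first for large $g$.
\end{proof}

\subsection{The proof of Lemma~\ref{lem:thin}}

Write $W=W_L(H)$.
There are $n^2$ pair sites, each with at most $W$ items.
At most $W$ short cycles pass through any vertex.
So there are at most $nW$ cycle sites, each with at most $LW$ items.
Therefore
\[
\Psi(H)\leq n^2W^p+nW(LW)^p\leq2n^2(LW)^{p+1}.
\]
The girth stays at least $g$ in every lift, so we may apply Lemma~\ref{lem:potential} repeatedly with the same $g$, $L$ and $p$.
Within the stated number of steps we reach a graph $H'$ with $\Psi(H')<1$.
This graph has no crowded site.
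For pair sites this gives $W_L(H')<4^pg^6\leq g^7$.
For cycle sites it gives Property b., since every other short cycle that meets $C$ contributes an item to $C$. \qed

\section{The Tower}\label{sec:tower}

We can now prove Theorem~\ref{thm:main}.
We must build an infinite Ramanujan tower over $G$ in which the girth is at least $(1-o(1))\log_\Lambda n$, where $n$ is the number of vertices.

\subsection{The base case}

Let $H$ be any cover of $G$, and let $g$ be its girth.
Apply Lemma~\ref{lem:break} with $L=g$ and with $R$ equal to the number of cycles of length $g$.
This gives a Ramanujan tower over $H$ that increases the girth.
Starting from $G$ and repeating, we reach a graph $H_0$ of girth at least $g_0$, where $g_0$ is a constant large enough for all of the estimates in Section~\ref{sec:inductions} and below.
The graph $H_0$ may be very large, but its size is a constant.

\subsection{The inductive step}

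Suppose that $H_k$ has been constructed and has girth at least $g_k$.
Let $\eps_k$, $L_k$ and $p_k$ be given by \eqref{eq:params} with $g=g_k$.
Apply Lemma~\ref{lem:thin} to $H_k$, and then Lemma~\ref{lem:break} with $R=2\cdot4^{p_k}\leq2\sqrt{g_k}$.
Call the resulting graph $H_{k+1}$ and set $g_{k+1}=L_k+1$.
Then
\begin{equation}\label{eq:invariant}
\girth(H_{k+1})\geq g_{k+1}\AND W_{g_{k+1}-1}(H_{k+1})\leq g_k^7\leq g_{k+1}^7 .
\end{equation}
We also have
\begin{equation}\label{eq:growth}
(1+\eps_k)g_k\leq g_{k+1}\leq(1+2\eps_k)g_k .
\end{equation}
The $g_k$ are strictly increasing integers, so $\eps_k\to0$.
The upper bound in \eqref{eq:growth} then forces $\sum_k\eps_k=\infty$.

It remains to bound $y_k=\log_\Lambda|V(H_k)|$.
Fix $k\geq1$ and drop the subscript from $g$, $\eps$, $L$ and $p$.
A walk of length at most $L$ consists of a walk of length at most $L-g+1$ followed by one of length at most $g-1$.
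By (W1) and \eqref{eq:invariant},
\[
W_L(H_k)=O\big(\Lambda^{L-g+1}g^7\big),
\qquad\text{so}\qquad
\log_\Lambda\big(L\,W_L(H_k)\big)\leq\eps g+O(\log g).
\]
Each lift adds $\log_\Lambda2$ to the logarithm of the number of vertices.
Adding the heights of the two towers gives
\[
y_{k+1}\leq y_k+\frac{2y_k}{p-4}+\frac{p+1}{p-4}\big(\eps g+O(\log g)\big)+O(\sqrt g).
\]
Now $1/(p-4)=O(\eps^2)$, and both $\log g$ and $\sqrt g$ are $O(\eps^2g)$.
So there is a constant $K_3$, independent of the choice of $g_0$, with
\[
y_{k+1}\leq(1+K_3\eps_k^2)\,y_k+(\eps_k+K_3\eps_k^2)\,g_k .
\]
Let $a_k=\max\{y_k/g_k-1,\,0\}$.
Dividing by the lower bound in \eqref{eq:growth}, we find that for large $k$
\[
a_{k+1}\leq\frac{(1+K_3\eps_k^2)\,a_k+2K_3\eps_k^2}{1+\eps_k}\leq\Big(1-\frac{\eps_k}2\Big)a_k+2K_3\eps_k^2 .
\]
Fix $\delta>0$.
For large $k$ we have $2K_3\eps_k^2\leq\delta\eps_k/2$, and hence
\[
a_{k+1}-\delta\leq(1-\eps_k/2)(a_k-\delta).
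\]
Since $\sum_k\eps_k=\infty$, it follows that $\limsup_k a_k\leq\delta$.
Thus $a_k\to0$, which says that $y_k\leq(1+o(1))g_k$.

Finally, let $G_j$ be any graph of the tower between $H_k$ and $H_{k+1}$.
Its girth is at least $g_k$, and by \eqref{eq:growth}
\[
\log_\Lambda|V(G_j)|\leq y_{k+1}\leq(1+o(1))g_{k+1}=(1+o(1))g_k .
\]
This proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:bireg}]
Take $G=K_{c,d}$, whose eigenvalues are $0$ and $\pm\sqrt{cd}$.
Here $\rho=\sqrt{c-1}+\sqrt{d-1}\leq\sqrt{cd}$.
Every $G_j$ is simple, bipartite and $(c,d)$-biregular.
Each signed adjacency matrix in the tower has a symmetric spectrum, so all new eigenvalues lie in $(-\rho,\rho)$.
In particular $\sqrt{cd}$ remains a simple eigenvalue, so $G_j$ is connected, and it is Ramanujan.
\end{proof}

\section{Illustrative Examples}\label{sec:examples}

\subsection{The biregular weights}

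For $G=K_{c,d}$, Lemma~\ref{lem:weights} can be checked by hand.
Take $h_e=1$ and
\[
\gamma_e=\begin{cases}1/\sqrt{d-1}&\text{if $e$ points to a vertex of degree $c$,}\\[2pt]
1/\sqrt{c-1}&\text{if $e$ points to a vertex of degree $d$.}\end{cases}
\]
Then $P$ is the uniform nonbacktracking random walk, and a cycle of length $\ell$ has weight $\Lambda^{-\ell/2}$.
There are about $\Lambda^\ell$ walks of length $\ell$ from a vertex, so the weights themselves are far from summable, while their squares are probabilities.
This is why the proof of Theorem~\ref{thm:test} uses the second moment of $f_s(\rho)$.

For $d=7$, the first degree $d\geq3$ for which $d-1$ is not a prime power, Corollary~\ref{cor:bireg} gives bipartite graphs with second eigenvalue below $2\sqrt6$ and girth $(1-o(1))\log_6n$.
For $(c,d)=(3,6)$, a common choice in coding theory, it gives second eigenvalue below $\sqrt2+\sqrt5$ and girth $(2-o(1))\log_{10}n$.

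\subsection{The effect of one cycle}

Let $H=G=K_{2,3}$, so that $\rho=1+\sqrt2\approx2.414$.
The all-positive signing has largest eigenvalue $\sqrt6\approx2.449$ and is not Ramanujan.
Fix a $4$-cycle $C$.
Deleting it leaves a single vertex, so \eqref{eq:expand} gives the following expected polynomials.
\[
\begin{array}{l|l|l}
\text{Sign of }C&\text{Expected polynomial}&\text{Largest root}\\\hline
\text{positive}&x^5-6x^3+4x&2.288\\
\text{random}&x^5-6x^3+6x&2.175\\
\text{negative}&x^5-6x^3+8x&2
\end{array}
\]
The choice that removes $C$ from the lift is also the one that lowers the largest root, as in Lemma~\ref{lem:negative}.

\section{Further Research}\label{sec:further}

Our method controls one edge of the spectrum, which gives both edges only for bipartite graphs.
It would be interesting to find nonbipartite Ramanujan graphs of logarithmic girth in every degree.
Lemma~\ref{lem:negative} has no two-sided version for arbitrary regular graphs, because the signing conjecture of Bilu and Linial is false \cite{Xu1}.
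We also do not bound the smallest nonzero singular value of the biregular graphs, which the stronger notion of a Ramanujan bigraph in \cite{EFMP} requires.

The proof shows existence only, since the selection uses values of matching polynomials.
A polynomial time algorithm for finding Ramanujan signings of bipartite graphs has recently been given in \cite{Xu2}.
We do not know whether such an algorithm can also satisfy the conclusion of Theorem~\ref{thm:test}.

The bipartite graphs of \cite{LPS} have girth $(4/3-o(1))\log_{d-1}n$, and we do not reach this constant.
Lemma~\ref{lem:break} needs the short cycles to be nearly disjoint, and this fails for typical graphs at lengths beyond $\log_\Lambda n$.

Finally, our graphs have sizes $2^j|V(G)|$, whereas the rectangular additive convolution produces Ramanujan graphs of every size allowed in \cite{GM2}.
A version of Theorem~\ref{thm:test} for the interlacing family of \cite{GM2} might give logarithmic girth at all of those sizes.
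The missing ingredient is a second moment bound to replace \eqref{eq:entropy}.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $T$ be the universal cover of $G$.
For a directed edge $e$ of $G$, choose a lift of $e$ to $T$ and delete it.
Let $T_e$ be the component that contains its head, with that head as the root.
The adjacency operator of $T_e$ has norm at most $\rho$.
For $x>\rho$, let $\gamma_e(x)$ be the diagonal entry of $(x-A_{T_e})^{-1}$ at the root.
The Neumann series shows that $\gamma_e(x)$ is positive and increases as $x$ decreases.

Taking Schur complements at the root of $T_e$, and at a lift $\tilde v$ of a vertex $v$ in $T$, gives
\[
\frac1{\gamma_e(x)}=x-\sum_{f:\,e\to f}\gamma_f(x)
\AND
\frac1{(x-A_T)^{-1}(\tilde v,\tilde v)}=x-\sum_{w\sim v}\gamma_{(v,w)}(x).
\]
The second quantity is positive, so $\gamma_e(x)<x$ for every $e$.
Hence the limits $\gamma_e=\lim_{x\downarrow\rho}\gamma_e(x)$ are positive and finite.
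They satisfy Property a., and the numbers
\[
t_v:=\rho-\sum_{w\sim v}\gamma_{(v,w)}
\]
are nonnegative.

Let $Q_x(e,f)=\gamma_f(x)^2$ if $e\to f$, and $Q_x(e,f)=0$ otherwise.
Consider the column of $(x-A_{T_e})^{-1}$ indexed by the root.
Its entry at the vertex reached by a walk $e\to e_1\to\dots\to e_k$ is $\gamma_e(x)\gamma_{e_1}(x)\cdots\gamma_{e_k}(x)$.
This column is square summable, so $\sum_kQ_x^k$ converges and $Q_x$ has spectral radius less than $1$.
The limit $Q$ of $Q_x$ as $x\downarrow\rho$ is therefore an irreducible nonnegative matrix of spectral radius at most $1$.
Its Perron vector $h$ is positive and satisfies $Qh\leq h$, which is Property c.

If the head of $e$ has degree at least $3$, then row $e$ of $P$ has at least two positive entries.
So all entries in such rows are bounded by a constant smaller than $1$.
Since $G$ is connected and is not a cycle, any $|V(G)|+1$ consecutive edges of a walk include an edge of this kind.
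This proves Property d.

For Property b.\ we must show that every $t_v$ is positive.
For $e=(u,v)$, Property a.\ reads $1/\gamma_e=t_v+\gamma_{\bar e}$.
Together with the same identity for $\bar e$, this gives
\[
\gamma_e\,t_v=1-\gamma_e\gamma_{\bar e}=\gamma_{\bar e}\,t_u .
\]
If one $t_v$ were zero, then by connectedness all of them would be, and $\gamma_e\gamma_{\bar e}=1$ for every $e$.
The weights of the two orientations of a cycle of $G$ would then have product $1$.
But Property d., applied to a walk that winds many times around the cycle, shows that each of these weights is less than $1$.
So every $t_v$ is positive, and Property b.\ holds after increasing $K_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} N. Alon, S. Ganguly and N. Srivastava, High-girth near-Ramanujan graphs with localized eigenvectors, \emph{Israel J. Math.} 246 (2021).

\bibitem{AFH} O. Angel, J. Friedman and S. Hoory, The non-backtracking spectrum of the universal cover of a graph, \emph{Trans. Amer. Math. Soc.} 367 (2015).

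\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006).

\bibitem{ES} P. Erd\H{o}s and H. Sachs, Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl, \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe} 12 (1963).

\bibitem{EFMP} S. Evra, B. Feigon, K. Maurischat and O. Parzanchevski, Ramanujan bigraphs, arXiv:2312.06507.

\bibitem{Gallager} R. G. Gallager, \emph{Low-Density Parity-Check Codes}, MIT Press, 1963.

\bibitem{Godsil} C. D. Godsil, \emph{Algebraic Combinatorics}, Chapman and Hall, 1993.

\bibitem{GG} C. D. Godsil and I. Gutman, On the matching polynomial of a graph, in \emph{Algebraic Methods in Graph Theory}, North-Holland, 1981.

\bibitem{GM1} A. Gribinski and A. W. Marcus, A rectangular additive convolution for polynomials, arXiv:1904.11552.

\bibitem{GM2} A. Gribinski and A. W. Marcus, Existence and polynomial time construction of biregular, bipartite Ramanujan graphs of all degrees, arXiv:2108.02534.

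\bibitem{HPS} C. Hall, D. Puder and W. F. Sawin, Ramanujan coverings of graphs, \emph{Adv. Math.} 323 (2018).

\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972).

\bibitem{Hoory} S. Hoory, On the girth of graph lifts, arXiv:2401.01238.

\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.

\bibitem{LS} N. Linial and M. Simkin, A randomized construction of high girth regular graphs, \emph{Random Structures Algorithms} 58 (2021).

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988).

\bibitem{MSS1} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families I: Bipartite Ramanujan graphs of all degrees, \emph{Ann. of Math.} 182 (2015).

\bibitem{MSS4} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families IV: Bipartite Ramanujan graphs of all sizes, \emph{SIAM J. Comput.} 47 (2018).

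\bibitem{Margulis} G. A. Margulis, Explicit group-theoretic constructions of combinatorial schemes and their applications in the construction of expanders and concentrators, \emph{Problems Inform. Transmission} 24 (1988).

\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} 32 (1986).

\bibitem{Morgenstern} M. Morgenstern, Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$, \emph{J. Combin. Theory Ser. B} 62 (1994).

\bibitem{Paredes} P. Paredes, Spectrum preserving short cycle removal on regular graphs, \emph{STACS} 2021.

\bibitem{Xu1} Z. Xu, A 3-regular counterexample to the Bilu--Linial signing conjecture, arXiv:2609.15591.

\bibitem{Xu2} Z. Xu, A deterministic polynomial-time algorithm for the Bilu--Linial signing problem on bipartite graphs, arXiv:2610.09972.

\end{thebibliography}

\end{document}
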